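\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Le}{Lemma}[section]
\newtheorem{St}[Le]{Proposition}
\newtheorem{Rem}[Le]{Remark}
\newtheorem{Th}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scalprod}[2]{\langle{#1},{#2}\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\BV}{BV}

\title{Canceling operators and oscillating multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a multiplier theorem of Mikhlin--H\"ormander type for the Sobolev space~$\dot W_1^1(\R^d)$, $d\geq 2$. In addition to H\"ormander's condition, it suffices that the dyadic pieces of the symbol be summable in a Besov space of smoothness~$\frac12$, and this exponent is the best possible in every dimension. The theorem extends to summable vector fields under any smooth canceling constraint. We also show that strongly singular multipliers and pseudodifferential operators of the critical order map the constrained space to~$L_1$ if and only if the constraint is canceling.
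\end{abstract}

\section{Introduction}
Let~$S$ be the Fourier multiplier on the plane with the symbol~$\chi(\xi)|\xi|^{-1/2}e^{i|\xi|^{1/2}}$, where the smooth function~$\chi$ vanishes near the origin and equals one near infinity. Compare the estimates
\begin{equation}\label{Basic}
\|Su\|_{L_1}\lesssim \|u\|_{L_1(\R^2)};\qquad \|\nabla Su\|_{L_1}\lesssim \|\nabla u\|_{L_1(\R^2)}.
\end{equation}
The sign~$\lesssim$ hides a constant that does not depend on the functions involved. The first estimate fails, and its classical substitute has the Hardy space~$H_1$ on the right, see~\cite{FS,Miyachi}. We will see that the second one holds. Hardy space theory does not explain this: a summable gradient need not lie in~$H_1$, and the Riesz transforms are unbounded on~$\dot W_1^1$.

Most of what is known about Fourier multipliers of~$\dot W_1^1(\R^d)$, $d\geq2$, is negative. Bonami and Poornima~\cite{BP} showed that a non-constant symbol homogeneous of order zero is never a multiplier, so the theorem of Mikhlin and H\"ormander~\cite{Hormander} fails on this space. Kazaniecki and Wojciechowski~\cite{KW} proved that multipliers are continuous, see also~\cite{Curca}. On the other hand, Poornima~\cite{Poornima} deduced from Ornstein's non-inequality~\cite{Ornstein} that some multipliers are not Fourier transforms of measures. This leaves the problem of finding a multiplier theorem for~$\dot W_1^1$, that is, a condition on the size and smoothness of the symbol that gives boundedness without forcing the kernel to be a measure. We are not aware of an earlier result of this kind.

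We set~$\hat f(\xi)=\int f(x)e^{-i\scalprod{x}{\xi}}dx$ and write~$m(D)$ for the multiplier with the symbol~$m$. Fix a smooth radial function~$\phi\geq0$ supported in~$\{\frac12\leq|\xi|\leq2\}$ such that~$\sum_{j\in\Z}\phi(2^{-j}\xi)=1$ for~$\xi\ne0$, and put
\begin{equation}
\Delta_j=\phi(2^{-j}D),\qquad m_j(\xi)=\phi(\xi)m(2^j\xi).
\end{equation}
Let~$\psi_n=\phi(2^{-n}\,\cdot\,)$ for~$n\geq1$ and~$\psi_0=1-\sum_{n\geq1}\psi_n$. The smoothness of a symbol will be measured in the Sobolev spaces~$W_2^s$ and in the Besov norms
\begin{equation}
\|h\|_{B^s_{\infty,1}}=\sum_{n\geq0}2^{ns}\big\|\F[\psi_n\F^{-1}h]\big\|_{L_\infty}.
\end{equation}

\begin{Th}\label{SobolevTheorem}
Let~$d\geq2$ and~$s>\frac d2$. Then
\begin{equation}
\|\nabla m(D)u\|_{L_1}\lesssim\Big(\sup_{j\in\Z}\|m_j\|_{W_2^s}+\sum_{j\in\Z}\|m_j\|_{B^{1/2}_{\infty,1}}\Big)\|\nabla u\|_{L_1},\qquad u\in C_0^\infty(\R^d).
\end{equation}
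For every~$s$, the inequality becomes false if~$\frac12$ is decreased or if the sum is replaced with an~$\ell_r$ norm, $r>1$.
\end{Th}

The supremum is the quantity from H\"ormander's theorem. The sum should be compared with Bernstein's condition for integrability of the kernel, which requires summability with~$\frac d2$ derivatives. On gradients, the number of derivatives drops to its one-dimensional value.

The gain comes from the constraint satisfied by~$\nabla u$, and we will treat general constraints. Let~$\Omega$ be a smooth mapping of~$S^{d-1}$ to the Grassmannian of~$k$-dimensional subspaces of~$\Co^\ell$, $k\geq1$. Following~\cite{RW,ASW}, we consider
\begin{equation}
W_1^\Omega=\big\{f\in L_1(\R^d,\Co^\ell)\ \big|\ \hat f(\xi)\in\Omega(\xi/|\xi|)\ \text{ for all }\xi\ne0\big\}.
\end{equation}
The main example is~$\Omega(\zeta)=\operatorname{Im}A(\zeta)$ for a homogeneous differential operator~$A$ of constant rank; in this case~$Au\in W_1^\Omega$ for all test functions~$u$. One says that~$\Omega$ is canceling if~$\bigcap_\zeta\Omega(\zeta)=\{0\}$. Building on the work of Bourgain and Brezis~\cite{BB}, Van Schaftingen~\cite{VS} showed that for elliptic~$A$ this condition is equivalent to the limiting Sobolev inequality. Stolyarov~\cite{StolyarovHLS,StolyarovAniso} obtained the corresponding Hardy--Littlewood--Sobolev inequalities with sharp Besov and Lorentz targets. Spector and Stolyarov~\cite{SS} introduced atomic spaces between~$H_1$ and the space of measures that support similar estimates. These results describe potentials, which improve summability. Our operators act from~$L_1$ to~$L_1$.

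We grade cancellation by an integer~$\kappa\in[1,d]$. Let us say that~$\Omega$ satisfies condition~$(C_\kappa)$ if for every non-zero~$e\in\Co^\ell$ there is a~$\kappa$-dimensional linear subspace~$L\subset\R^d$ such that
\begin{equation}\label{Ck}
e\notin\Omega(\zeta)\cap\Omega(-\zeta)\qquad\text{for all }\zeta\in L\cap S^{d-1}.
\end{equation}
Condition~$(C_1)$ says that~$\Omega$ is canceling. For differential constraints, $(C_\kappa)$ is the triviality of the~$\kappa$-wave cone of Arroyo-Rabasa, De Philippis, Hirsch, and Rindler~\cite{ADHR}. Gradients satisfy~$(C_{d-1})$.

\begin{Th}\label{MultiplierTheorem}
Let~$\Omega$ satisfy~$(C_\kappa)$. The inequality
\begin{equation}\label{MainInequality}
\sum_{j\in\Z}\|m(D)\Delta_jf\|_{L_1}\lesssim\Big(\sup_{j\in\Z}\|m_j\|_{X}+\sum_{j\in\Z}\|m_j\|_{B^{\tau}_{\infty,1}}\Big)\|f\|_{L_1},\qquad f\in W_1^\Omega,
\end{equation}
holds in each of the following two cases\textup:
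\begin{enumerate}[\upshape(a)]
\item $X=W_2^s$ with~$s>\frac d2$, and~$\tau=\frac{d-\kappa}{2}$\textup;
\item $X=B^{d/2}_{\infty,1}$, and~$\tau>\frac{d-\kappa}{2}$.
\end{enumerate}
In particular, $m(D)$ acts boundedly on~$W_1^\Omega$ whenever the quantity in parentheses is finite.
\end{Th}

Case~(b) covers strongly singular multipliers of the critical order, such as the operator~$S$ in~\eqref{Basic}. Translation invariance of the operator is not important for the method. Recall that the class~$S^\mu_{\rho,\delta}$ is defined by the bounds
\begin{equation}
|\partial_x^\beta\partial_\xi^\alpha a(x,\xi)|\leq C_{\alpha,\beta}(1+|\xi|)^{\mu-\rho|\alpha|+\delta|\beta|}.
\end{equation}
Fefferman~\cite{Fefferman} proved that the operators of order~$\mu=-\frac d2(1-\rho)$ map~$H_1$ to~$L_1$ when~$\delta<\rho<1$. We characterize the constraints that can replace the Hardy space in this theorem.

\begin{Th}\label{PseudoTheorem}
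Let~$0\leq\delta\leq\rho<1$ and~$\mu=-\frac d2(1-\rho)$. All the operators~$a(x,D)$ with~$a\in S^\mu_{\rho,\delta}$ map~$W_1^\Omega$ to~$L_1$ boundedly if and only if~$\Omega$ is canceling.
\end{Th}

\begin{Rem}
The proofs see~$f$ only through its Poisson extension. So they apply without change to finite vector measures with the same constraint, and~$m(D)f$ is a summable function even if~$f$ is singular. Thus, the multipliers of Theorem~\ref{SobolevTheorem} map~$\BV$ to~$\dot W_1^1$.
\end{Rem}

A few words on the method and its origin. As in~\cite{Hormander,Fefferman}, we cut the kernel into pieces of bounded support and estimate each piece through~$L_2$. The task is then to sum local~$L_2$ norms of~$f$ over all frequencies, on cubes whose size may shrink as the frequency grows. To do this, we separate the cubes where~$f$ looks like a fixed vector times a positive function from the cubes where smoothing visibly decreases the~$L_1$ norm. This dichotomy, and the telescoping sum that pays for the cubes of the second kind, are taken from the martingale model of Ayoush, Stolyarov, and Wojciechowski~\cite{ASW} and from~\cite{StolyarovHLS}. We implement it with the Poisson kernel and with an explicit estimate in place of a compactness argument. As a result, all the constants depend polynomially on the ratio of two consecutive scales. We may therefore let this ratio vary from one piece of the kernel to another, and this is how we reach the exact exponent in case~(a).

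Section~\ref{S2} contains a more general theorem, the lemmas behind it, and the sharpness statement. The proofs are in Section~\ref{S3}. In Section~\ref{S4}, we derive Theorem~\ref{SobolevTheorem} and the second inequality in~\eqref{Basic}, and list the questions that remain open.

\section{Operators of bounded range and a decomposition lemma}\label{S2}
Let~$P_t(x)=c_dt(t^2+|x|^2)^{-\frac{d+1}{2}}$ be the Poisson kernel, so that~$\hat P_t(\xi)=e^{-t|\xi|}$. For~$f\in W_1^\Omega$ we write
\begin{equation}
u_j=P_{2^{-j}}*f,\qquad j\in\Z.
\end{equation}
These functions belong to~$W_1^\Omega\cap L_2$. We say that a bounded linear operator~$T$ on~$L_2(\R^d)$ has range~$r$ if~$\supp Th$ lies in the closed~$r$-neighborhood of~$\supp h$ for all~$h$. Scalar operators are applied to vector functions coordinatewise.

\begin{Th}\label{GeneralTheorem}
Let~$\Omega$ satisfy~$(C_\kappa)$. For~$j\in\Z$ and~$n\geq0$, let~$T_{j,n}$ be an operator of range~$2^{n+1-j}$, and let~$t_{j,n}$ be its norm on~$L_2$. Assume one of the following\textup:
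\begin{enumerate}[\upshape(a)]
\item $\|T_{j,n}\|_{L_1\to L_1}\leq B2^{-\gamma n}$ for some~$\gamma>0$ and all~$j,n$, and~$\tau=\frac{d-\kappa}{2}$\textup;
\item $\sum_n2^{nd/2}t_{j,n}\leq B$ for all~$j$, and~$\tau>\frac{d-\kappa}{2}$.
\end{enumerate}
Then
\begin{equation}
\sum_{j,n}\|T_{j,n}u_j\|_{L_1}\lesssim\Big(B+\sum_{j,n}2^{n\tau}t_{j,n}\Big)\|f\|_{L_1},\qquad f\in W_1^\Omega.
\end{equation}
\end{Th}

The constraint enters only through the next lemma. It is a quantitative form of a principle used in~\cite{RW,ADHR}: a constrained function with almost constant direction cannot concentrate.

\begin{Le}\label{Concentration}
Let~$\Omega$ satisfy~$(C_\kappa)$. Let~$R$ be a cube with center~$z$ and side length~$r\leq1$. For every~$g\in W_1^\Omega$ and every unit vector~$e\in\Co^\ell$,
\begin{equation}
\int_R|g|\lesssim r^\kappa\int_{\R^d}P_1(y-z)|g(y)|\,dy+\int_{\R^d}P_1(y-z)\big|g(y)-|g(y)|e\big|\,dy.
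\end{equation}
The constant depends on~$\Omega$ only.
\end{Le}

Denote by~$\D_l$ the collection of dyadic cubes of side length~$2^{-l}$, and set
\begin{equation}
[h]_{j,n}=2^{-jd/2}\sum_{Q\in\D_{j-n}}\|h\|_{L_2(Q)}.
\end{equation}
This quantity does not increase with~$n$. If~$Q\in\D_{j-n}$, then the function~$T_{j,n}[h\mathbf 1_Q]$ is supported in a set of measure~$O(2^{(n-j)d})$. By the Cauchy--Schwarz inequality and summation over~$Q$,
\begin{equation}\label{Local}
\|T_{j,n}h\|_{L_1}\lesssim2^{nd/2}t_{j,n}[h]_{j,n'},\qquad0\leq n'\leq n.
\end{equation}
For an integer~$N\geq1$, put
\begin{equation}
\delta^N_l=\|u_{l+N}\|_{L_1}-\|u_l\|_{L_1}.
\end{equation}
The norms~$\|u_l\|_{L_1}$ are non-decreasing in~$l$ and do not exceed~$\|f\|_{L_1}$. Hence
\begin{equation}\label{Telescope}
\delta_l^N\geq0,\qquad\sum_{l\in\Z}\delta^N_l\leq N\|f\|_{L_1}.
\end{equation}

\begin{Le}\label{Decomposition}
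Let~$\Omega$ satisfy~$(C_\kappa)$. There is a constant~$C\geq1$, depending on~$\Omega$ only, with the following property. For all~$f\in W_1^\Omega$ and all integers~$j$, $N\geq1$, and~$K\geq0$, one may write~$u_j=g+\sum_{i=0}^Kb_i$ in such a way that
\begin{gather}
[g]_{j,KN}\leq C^{K+1}2^{-\kappa KN/2}\|f\|_{L_1},\label{Good}\\
\|b_i\|_{L_1}+2^{\kappa iN/2}[b_i]_{j,iN}\leq C^{i+1}2^{3\kappa N}\delta^N_{j-iN},\qquad0\leq i\leq K.\label{Bad}
\end{gather}
\end{Le}

It is essential that~$C$ does not depend on~$N$. We finish the section with the necessary conditions.

\begin{St}\label{Sharpness}
Assume there are a non-zero vector~$e$ and a linear subspace~$L'\subset\R^d$ of dimension~$\nu\geq1$ such that~$e\in\Omega(\zeta)$ for all~$\zeta\in L'\cap S^{d-1}$. Let~$s,\tau>0$ and~$r\geq1$, and let~$X$ be either~$W_2^s$ or~$B^s_{\infty,1}$. If
\begin{equation}\label{Hypothetical}
\|m(D)f\|_{L_1}\lesssim\Big(\sup_j\|m_j\|_X+\Big(\sum_j\|m_j\|^r_{B^\tau_{\infty,1}}\Big)^{1/r}\Big)\|f\|_{L_1}
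\end{equation}
for all~$m\in C_0^\infty(\R^d\setminus\{0\})$ and~$f\in W_1^\Omega$, then~$r=1$, $\tau\geq\frac\nu2$, and~$\max(s,\tau)\geq\frac d2$.
\end{St}

\section{Proofs}\label{S3}
For~$\xi\ne0$, we denote by~$\pi(\xi)$ the orthogonal projection onto~$\Omega(\xi/|\xi|)$ and by~$\Pi(\xi)$ the complementary projection. Both functions are smooth and homogeneous of order zero.

\begin{proof}[Proof of Lemma~\ref{Concentration}]
We may take~$z=0$. A subspace that satisfies~\eqref{Ck} for a vector~$e$ also does so for all nearby vectors. By compactness of the unit sphere of~$\Co^\ell$, there is~$c>0$ such that every unit vector~$e$ admits a~$\kappa$-dimensional subspace~$L$ with
\begin{equation}\label{Uniform}
\max\big(|\Pi(\xi)e|,|\Pi(-\xi)e|\big)\geq c,\qquad\xi\in L\setminus\{0\}.
\end{equation}
Put~$\lambda=|g|$, $w=g-\lambda e$, and~$\mathcal E=\int P_1|w|$. Fix a radial Schwartz function~$\eta\geq0$ such that~$\eta\geq1$ on the ball of radius~$\sqrt d$ and~$\hat\eta$ has compact support. We claim that for a sufficiently large constant~$M$,
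\begin{equation}\label{HighFrequency}
|\widehat{\eta\lambda}(\xi)|\lesssim\mathcal E,\qquad\xi\in L,\quad|\xi|\geq M.
\end{equation}
The function~$\eta\lambda$ is real, so the left hand side is even in~$\xi$. By~\eqref{Uniform}, we may assume~$|\Pi(\xi)e|\geq c$. If~$M$ is large, then~$|\Pi(\xi')e|\geq c/2$ for all~$\xi'\in\xi-\supp\hat\eta$. For these~$\xi'$, the identity~$\Pi(\xi')\hat g(\xi')=0$ gives
\begin{equation}
\hat\lambda(\xi')=-\frac{\scalprod{\hat w(\xi')}{\Pi(\xi')e}}{|\Pi(\xi')e|^2}.
\end{equation}
We substitute this into~$\widehat{\eta\lambda}=(2\pi)^{-d}\hat\eta*\hat\lambda$. The function
\begin{equation}
\xi'\mapsto\hat\eta(\xi-\xi')\frac{\Pi(\xi')e}{|\Pi(\xi')e|^2}
\end{equation}
is supported in a ball of fixed radius, and each of its derivatives is bounded uniformly in~$\xi$ and~$e$. Its inverse Fourier transform is therefore~$O(P_1)$, which proves~\eqref{HighFrequency}.

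Let~$x_L$ be the orthogonal projection of~$x$ onto~$L$, and let~$\theta$ be the Fourier transform on~$L$ of the restriction~$\eta|_L$. Up to rotation, $\theta$ is a fixed Schwartz function. Since~$\eta(x)\eta(x_L/r)\geq1$ on~$R$,
\begin{equation}
\int_R\lambda\leq\int_{\R^d}\eta(x_L/r)\eta(x)\lambda(x)\,dx\lesssim r^\kappa\int_L|\theta(r\xi)|\,|\widehat{\eta\lambda}(\xi)|\,d\xi.
\end{equation}
The region~$|\xi|\leq M$ contributes at most a constant times~$r^\kappa\int\eta\lambda\lesssim r^\kappa\int P_1\lambda$. By~\eqref{HighFrequency}, the remaining region contributes~$O(\mathcal E)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Decomposition}]
Assume~$f\ne0$. All the implicit constants in this proof depend on~$\Omega$ only. Define
\begin{equation}
v_l=P_{2^{-l}-2^{-l-N}}*|u_{l+N}|.
\end{equation}
By the semigroup property, $v_l\geq|u_l|$; also~$v_l>0$. For~$Q\in\D_l$, let
\begin{equation}
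\mass(Q)=\int_Qv_l,\qquad\delta(Q)=\int_Q(v_l-|u_l|).
\end{equation}
Then
\begin{equation}\label{Totals}
\sum_{Q\in\D_l}\mass(Q)\leq\|f\|_{L_1},\qquad\sum_{Q\in\D_l}\delta(Q)=\delta_l^N.
\end{equation}
The parameter~$t=2^{-l}-2^{-l-N}$ lies between~$2^{-l-1}$ and~$2^{-l}$. So~$P_t(x-y)$ and~$P_{2^{-l}}(z-y)$ are comparable for all~$x,z\in Q$ and~$y\in\R^d$, with dimensional constants. It follows that~$v_l$ is comparable to~$\mass(Q)/|Q|$ on~$Q$, and
\begin{equation}\label{Harnack}
\|u_l\|_{L_2(Q)}\lesssim2^{ld/2}\mass(Q),\qquad\int_Q|u_{l+N}|\lesssim\mass(Q).
\end{equation}

Put~$\eps=2^{-2\kappa N}\leq\frac14$ and call~$Q$ flat if~$\delta(Q)\leq\eps\,\mass(Q)$. By the children of~$Q\in\D_l$ we mean the cubes of~$\D_{l+N}$ contained in~$Q$. We claim that there is a constant~$C_0\geq1$ such that
\begin{align}
\sum_{R\text{ is a flat child of }Q}\mass(R)&\leq C_0\,\mass(Q)&&\text{for every }Q,\label{MassStep}\\
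\max_{R\text{ is a flat child of }Q}\mass(R)&\leq C_02^{-\kappa N}\mass(Q)&&\text{for flat }Q.\label{DecayStep}
\end{align}
If~$R$ is a flat child of~$Q\in\D_l$, then~$\mass(R)\leq2\int_R|u_{l+N}|$. Thus, \eqref{MassStep} follows from~\eqref{Harnack}.

To prove~\eqref{DecayStep}, we rescale and assume~$l=0$. Write~$h=u_N$ and~$t=1-2^{-N}$, so that~$u_0=P_t*h$ and~$v_0=P_t*|h|$. Since~$Q$ is flat, it contains a point~$x$ with~$v_0(x)-|u_0(x)|\leq\eps v_0(x)$. For~$e=u_0(x)/|u_0(x)|$, this means
\begin{equation}
\int_{\R^d}P_t(x-y)\big(|h(y)|-\operatorname{Re}\scalprod{h(y)}{e}\big)\,dy\leq\eps v_0(x).
\end{equation}
The identity~$\big|h-|h|e\big|^2=2|h|\big(|h|-\operatorname{Re}\scalprod he\big)$ and the Cauchy--Schwarz inequality yield
\begin{equation}
\int_{\R^d}P_t(x-y)\big|h(y)-|h(y)|e\big|\,dy\leq\sqrt{2\eps}\,v_0(x)\lesssim2^{-\kappa N}\mass(Q).
\end{equation}
Here we may replace~$P_t(x-y)$ with~$P_1(y-z)$, where~$z$ is the center of a child~$R$. Lemma~\ref{Concentration} with~$r=2^{-N}$ now gives~$\int_R|h|\lesssim2^{-\kappa N}\mass(Q)$, and~\eqref{DecayStep} follows.

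We turn to the decomposition. For~$R\in\D_j$, let~$R^{(i)}$ be the cube of~$\D_{j-iN}$ that contains~$R$. Let~$\mathcal B_i$, $0\leq i\leq K$, consist of the cubes~$R\in\D_j$ for which~$R^{(0)},\ldots,R^{(i-1)}$ are flat and~$R^{(i)}$ is not. Let~$\mathcal G$ consist of those for which all of~$R^{(0)},\ldots,R^{(K)}$ are flat. These families partition~$\D_j$. We define~$b_i$ and~$g$ as the restrictions of~$u_j$ to the unions of the cubes in~$\mathcal B_i$ and in~$\mathcal G$.

Fix a non-flat cube~$Q\in\D_{j-iN}$. We iterate~\eqref{MassStep} $i$ times. In estimating a single cube, we use~\eqref{MassStep} for the first step down from~$Q$ and~\eqref{DecayStep} for the other steps. This gives
\begin{equation}
\sum_{R\in\mathcal B_i,\ R\subset Q}\mass(R)\leq C_0^i\,\mass(Q),\qquad\max_{R\in\mathcal B_i,\ R\subset Q}\mass(R)\leq C_0^i2^{-\kappa(i-1)N}\mass(Q);
\end{equation}
both bounds are trivial for~$i=0$. Consequently, $\|b_i\|_{L_1(Q)}\leq C_0^i\mass(Q)$, and by~\eqref{Harnack},
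\begin{equation}
2^{-jd/2}\|b_i\|_{L_2(Q)}\lesssim\Big(\sum_{R\in\mathcal B_i,\ R\subset Q}\mass(R)^2\Big)^{1/2}\leq C_0^i2^{-\kappa(i-1)N/2}\mass(Q).
\end{equation}
Since~$Q$ is not flat, $\mass(Q)\leq2^{2\kappa N}\delta(Q)$. Summing over~$Q$ and using~\eqref{Totals}, we get~\eqref{Bad}.

For a flat cube~$Q\in\D_{j-KN}$ and the family~$\mathcal G$, estimate~\eqref{DecayStep} is available at all~$K$ steps. The same computation gives
\begin{equation}
2^{-jd/2}\|g\|_{L_2(Q)}\lesssim C_0^K2^{-\kappa KN/2}\mass(Q),
\end{equation}
and~\eqref{Good} follows from~\eqref{Totals}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{GeneralTheorem}]
Case~(a). Here we fix the number of steps and let their length depend on~$n$. Choose an integer~$K\geq6\kappa/\gamma$; the constants below may depend on it. By~\eqref{Harnack} and~\eqref{Totals}, $[u_j]_{j,0}\lesssim\|f\|_{L_1}$. So for~$n<K$, inequality~\eqref{Local} gives~$\|T_{j,n}u_j\|_{L_1}\lesssim t_{j,n}\|f\|_{L_1}$.

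For~$n\geq K$, apply Lemma~\ref{Decomposition} with~$N=\lfloor n/K\rfloor$. Then~$n-K<KN\leq n$ and~$2^{3\kappa N}\leq2^{\gamma n/2}$. We estimate~$T_{j,n}g$ by~\eqref{Local} and~\eqref{Good}, and~$T_{j,n}b_i$ by the~$L_1$ bound in~\eqref{Bad}:
\begin{equation}
\|T_{j,n}u_j\|_{L_1}\lesssim2^{n(d-\kappa)/2}t_{j,n}\|f\|_{L_1}+B2^{-\gamma n/2}\sum_{i=0}^K\delta^N_{j-iN}.
\end{equation}
For fixed~$n$, the sum over~$j$ of the second term is~$O(Bn2^{-\gamma n/2}\|f\|_{L_1})$ by~\eqref{Telescope}. This is summable in~$n$.

Case~(b). Now we fix the length of a step. Choose~$N$ so large that
\begin{equation}
C\leq2^{N(\tau-\frac{d-\kappa}{2})}\qquad\text{and}\qquad C2^{-\kappa N/2}\leq\tfrac12,
\end{equation}
where~$C$ comes from Lemma~\ref{Decomposition}; the constants below may depend on~$N$. Apply that lemma with~$K=\lfloor n/N\rfloor$. We obtain
\begin{equation}
2^{nd/2}[g]_{j,KN}\lesssim2^{n\tau}\|f\|_{L_1},\qquad[b_i]_{j,iN}\lesssim2^{-i}\delta^N_{j-iN}.
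\end{equation}
Since~$iN\leq KN\leq n$, inequality~\eqref{Local} applies to each of these functions. Therefore,
\begin{equation}
\sum_n\|T_{j,n}u_j\|_{L_1}\lesssim\sum_n2^{n\tau}t_{j,n}\|f\|_{L_1}+B\sum_{i\geq0}2^{-i}\delta^N_{j-iN}.
\end{equation}
Summation over~$j$ and~\eqref{Telescope} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MultiplierTheorem}]
Let~$m_{j,n}=\F[\psi_n\F^{-1}m_j]$ and~$T_{j,n}=m_{j,n}(2^{-j}D)$. This operator has range~$2^{n+1-j}$, and~$t_{j,n}=\|m_{j,n}\|_{L_\infty}$. Hence~$\sum_n2^{n\sigma}t_{j,n}=\|m_j\|_{B^\sigma_{\infty,1}}$ for every~$\sigma$. Moreover,
\begin{equation}
\|T_{j,n}\|_{L_1\to L_1}=\|\psi_n\F^{-1}m_j\|_{L_1}\lesssim2^{-n(s-\frac d2)}\|m_j\|_{W_2^s}.
\end{equation}
So each case of the theorem falls under the corresponding case of Theorem~\ref{GeneralTheorem}. Pick a function~$\Theta\in C_0^\infty(\R^d\setminus\{0\})$ that equals~$e^{|\xi|}$ on~$\supp\phi$. Then
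\begin{equation}
m(D)\Delta_jf=\Theta(2^{-j}D)\sum_nT_{j,n}u_j,
\end{equation}
and the operators~$\Theta(2^{-j}D)$ are uniformly bounded on~$L_1$. This proves~\eqref{MainInequality}. The series~$\sum_jm(D)\Delta_jf$ thus converges in~$L_1$, and the Fourier transform of its sum equals~$m\hat f$ away from the origin.
\end{proof}

The two remaining proofs use the test symbols
\begin{equation}
h_\Lambda(\xi)=\phi(\xi)e^{i\Lambda|\xi|^2},\qquad\Lambda\geq1.
\end{equation}
Their derivatives of order~$q$ are~$O(\Lambda^q)$, so their norms in~$W_2^s$ and~$B^s_{\infty,1}$ are~$O(\Lambda^s)$ for~$s>0$. Let~$L'$ be a subspace of dimension~$\nu\geq1$, and let~$\F_{L'}$ be the Fourier transform on it. The function~$\F_{L'}^{-1}[h_\Lambda|_{L'}]$ is the convolution of a fixed Schwartz function with a Fresnel kernel of modulus~$c\Lambda^{-\nu/2}$. Hence it is~$O(\Lambda^{-\nu/2})$, while its~$L_2$ norm does not depend on~$\Lambda$. It follows that
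\begin{equation}\label{Chirp}
\big\|\F_{L'}^{-1}[h_\Lambda|_{L'}]\big\|_{L_1(L')}\gtrsim\Lambda^{\nu/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{PseudoTheorem}]
Let~$\Omega$ be canceling. The part of~$a$ with bounded frequencies has a kernel that is~$O((1+|x-y|)^{-d-1})$, so it acts boundedly on~$L_1$. For~$j\geq1$, put
\begin{equation}
a_j(x,\xi)=a(x,\xi)\phi(2^{-j}\xi)e^{2^{-j}|\xi|},
\end{equation}
so that~$a(x,D)\Delta_jf=a_j(x,D)u_j$. Let~$T_{j,n}$ be the operator whose kernel is that of~$a_j(x,D)$ multiplied by~$\psi_n(2^j(x-y))$. It has range~$2^{n+1-j}$. For~$n\geq1$, its symbol is
\begin{equation}
a_{j,n}(x,\xi)=(2\pi)^{-d}\int_{\R^d}a_j(x,\xi-2^{j-n}\omega)\hat\phi(\omega)\,d\omega,
\end{equation}
and for~$n=0$ one replaces~$\phi$ with~$\psi_0$. All the moments of~$\hat\phi$ vanish. By Taylor's formula and the assumption~$\delta\leq\rho$,
\begin{equation}
|\partial_x^\beta\partial_\xi^\alpha a_{j,n}|\lesssim2^{j\rho(|\beta|-|\alpha|)}\Lambda_j^{-d/2}\min(1,2^{-n}\Lambda_j)^{d},\qquad\Lambda_j=2^{j(1-\rho)}.
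\end{equation}
The Calder\'on--Vaillancourt theorem~\cite{CV} says that the~$L_2$ norm of a pseudodifferential operator is bounded by the sup-norms of finitely many derivatives of its symbol. Applying it after a dilation by~$2^{j\rho}$, we get
\begin{equation}
t_{j,n}\lesssim\Lambda_j^{-d/2}\min(1,2^{-n}\Lambda_j)^d.
\end{equation}
Thus, $\sum_n2^{n\sigma}t_{j,n}\lesssim\Lambda_j^{\sigma-d/2}$ for~$0<\sigma\leq\frac d2$. Since~$\rho<1$, Theorem~\ref{GeneralTheorem}(b) applies with~$\kappa=1$, $\tau=\frac d2-\frac14$, and~$T_{j,n}=0$ for~$j\leq0$. It gives~$\sum_{j\geq1}\|a(x,D)\Delta_jf\|_{L_1}\lesssim\|f\|_{L_1}$, as required.

Now let~$\Omega$ be non-canceling. Then~$W_1^\Omega$ contains~$e\,L_1(\R^d)$ for some~$e\ne0$. If all the operators of the class were bounded on~$W_1^\Omega$, they would be bounded on~$L_1$. By the closed graph theorem, their norms would be uniformly bounded on bounded subsets of~$S^\mu_{\rho,\delta}$. The symbols
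\begin{equation}
\sum_{j=1}^M\pm\Lambda_j^{-d/2}h_{\Lambda_j}(2^{-j}\xi),\qquad M\geq1,
\end{equation}
with all choices of signs, form a bounded subset. By~\eqref{Chirp}, the kernel of each summand has~$L_1$ norm bounded away from zero. By the Khintchine and Minkowski inequalities, the kernel of the sum has~$L_1$ norm at least~$c\sqrt M$ for some choice of signs. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Sharpness}]
For~$m\in C_0^\infty(\R^d\setminus\{0\})$, denote by~$\|m\|_\Omega$ the norm of~$m(D)$ on~$W_1^\Omega$. Let~$e_1,\ldots,e_\ell$ be an orthonormal basis of~$\Co^\ell$. Define~$f_i\in W_1^\Omega$ by~$\hat f_i=\tilde\phi\,\pi e_i$, where~$\tilde\phi\in C_0^\infty(\R^d\setminus\{0\})$ equals one on~$\supp\phi$. The trace of~$\pi$ is~$k$, so
\begin{equation}
\sum_i\scalprod{h_\Lambda(D)f_i}{e_i}=k\,\F^{-1}h_\Lambda.
\end{equation}
By~\eqref{Chirp} and~\eqref{Hypothetical}, $\Lambda^{d/2}\lesssim\|h_\Lambda\|_\Omega\lesssim\Lambda^s+\Lambda^\tau$. Hence~$\max(s,\tau)\geq\frac d2$.

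Next, we show that
\begin{equation}\label{Restriction}
\big\|\F_{L'}^{-1}[m|_{L'}]\big\|_{L_1(L')}\lesssim\|m\|_\Omega.
\end{equation}
Write~$\xi=(\xi',\xi'')$ with~$\xi'\in L'$ and~$\xi''\perp L'$. Let~$w\in C_0^\infty(L'\setminus\{0\})$ equal one on the support of~$m|_{L'}$. Taking the difference of two dilates of a fixed bump function, we ensure~$\|\F_{L'}^{-1}w\|_{L_1}\lesssim1$. Fix a smooth compactly supported function~$w_0$ of~$\xi''$ with~$w_0(0)=1$, and define~$f_R\in W_1^\Omega$ by
\begin{equation}
\hat f_R(\xi)=w(\xi')w_0(R\xi'')\pi(\xi)e.
\end{equation}
The functions~$\hat f_R(\xi',\xi''/R)$ converge in~$C_0^\infty$ to~$w(\xi')w_0(\xi'')e$ as~$R\to\infty$. Therefore, $\limsup\|f_R\|_{L_1}\lesssim1$. The integral of~$m(D)f_R$ over the directions orthogonal to~$L'$ equals~$\F_{L'}^{-1}[m|_{L'}]e$. This proves~\eqref{Restriction}; if~$\nu=d$, the variable~$\xi''$ is simply absent.

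Apply~\eqref{Restriction} to~$m(\xi)=\sum_{i=1}^Mh_\Lambda(2^{-iJ}\xi)$ and let~$J\to\infty$. The kernels of the summands on~$L'$ are dilates of one summable function by increasingly separated factors. So the~$L_1$ norm of their sum tends to the sum of their norms. By~\eqref{Chirp} and~\eqref{Hypothetical},
\begin{equation}
M\Lambda^{\nu/2}\lesssim\Lambda^s+M^{1/r}\Lambda^\tau.
\end{equation}
Letting~$M\to\infty$, we get~$r=1$ and~$\Lambda^{\nu/2}\lesssim\Lambda^\tau$. Thus, $\tau\geq\frac\nu2$.
\end{proof}

\section{Examples}\label{S4}
\paragraph{Gradients and the proof of Theorem~\ref{SobolevTheorem}.} Let~$d\geq2$ and~$l\geq1$. The tensors~$\nabla^lu$ belong to~$W_1^\Omega$ with~$\Omega(\zeta)=\Co\,\zeta^{\otimes l}$. A non-zero tensor lies in~$\Omega(\zeta)$ for at most one pair~$\pm\zeta$, and some hyperplane avoids this pair. So~$(C_{d-1})$ holds, and Theorem~\ref{MultiplierTheorem}(a) gives the inequality in Theorem~\ref{SobolevTheorem}, also with~$\nabla^l$ in place of~$\nabla$.

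Proposition~\ref{Sharpness} applies with~$\nu=1$. Its test fields have spectrum in a compact set away from the origin and are Schwartz functions. They are therefore gradients of Schwartz functions, which may be approximated in~$\dot W_1^1$ by compactly supported ones. This proves the second statement of Theorem~\ref{SobolevTheorem}.

The symmetric gradient has the same sharp exponent~$\frac12$. Indeed, a non-zero quadratic form has at most two non-proportional linear factors, so~$(C_{d-1})$ holds, and the assumption of Proposition~\ref{Sharpness} is satisfied with~$\nu=1$.

\paragraph{Closed forms.} Closed~$p$-forms correspond to~$\Omega(\zeta)=\{e\mid\zeta\wedge e=0\}$. For a non-zero~$p$-form~$e$, the vectors~$\xi\in\R^d$ with~$\xi\wedge e=0$ constitute a subspace of dimension at most~$p$. Its dimension equals~$p$ for~$e=dx_1\wedge\ldots\wedge dx_p$. Hence, for~$1\leq p\leq d-1$, we may take~$\kappa=d-p$ and~$\nu=p$, and the sharp summability condition is
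\begin{equation}
\sum_j\|m_j\|_{B^{p/2}_{\infty,1}}<\infty.
\end{equation}
For divergence free vector fields, the exponent is~$\frac{d-1}{2}$.

By Proposition~\ref{Sharpness} and the closed graph theorem, whenever~$1\leq p<p'\leq d$, some symbol satisfying H\"ormander's condition is a multiplier on summable closed~$p$-forms and not on summable closed~$p'$-forms. The case~$p=1$, $p'=d$ shows that the symbols in Theorem~\ref{SobolevTheorem} need not be Fourier transforms of measures.

\paragraph{Oscillating multipliers.} Let~$a>0$, $a\ne1$, and
\begin{equation}\label{Oscillating}
m(\xi)=\chi(\xi)|\xi|^{-ad/2}e^{i|\xi|^a}.
\end{equation}
This symbol is a multiplier of~$H_1$ and is not a multiplier of~$L_1$, see~\cite{Miyachi}. Its pieces vanish for large negative~$j$ and satisfy
\begin{equation}\label{PiecesOfOscillating}
\|m_j\|_{B^s_{\infty,1}}\lesssim2^{ja(s-\frac d2)},\qquad s>0.
\end{equation}
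So Theorem~\ref{MultiplierTheorem}(b) applies with~$\kappa=1$ and~$\tau=\frac d2-\frac14$. We conclude that~\eqref{Oscillating} is a multiplier of~$W_1^\Omega$ if and only if~$\Omega$ is canceling. The choice~$d=2$, $a=\frac12$ yields the second inequality in~\eqref{Basic}.

Here is a scale invariant version. For~$d\geq2$, an integer~$l\geq1$, and~$a=\frac{2l}{d}$,
\begin{equation}\label{Dispersive}
\|e^{it|D|^a}u\|_{L_1}\lesssim\|u\|_{L_1}+|t|^{d/2}\|\nabla^lu\|_{L_1},\qquad t\in\R,\quad u\in C_0^\infty(\R^d).
\end{equation}
To see this, rescale to~$t=\pm1$. The symbol~$(1-\chi)e^{\pm i|\xi|^a}$ has a summable kernel. The remaining part of the left hand side is the norm of~$\sum_{|\alpha|=l}m^\alpha(D)\partial^\alpha u$, where
\begin{equation}
m^\alpha(\xi)=\frac{l!}{\alpha!}\,\chi(\xi)\frac{(-i\xi)^\alpha}{|\xi|^{2l}}e^{\pm i|\xi|^a}.
\end{equation}
These symbols satisfy~\eqref{PiecesOfOscillating}, and we apply Theorem~\ref{MultiplierTheorem}(b) to~$f=\nabla^lu$.

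The main case is~$a<1$, in which the dyadic pieces of the kernel concentrate in shrinking balls. For the Schr\"odinger group, $a=2$, inequality~\eqref{Dispersive} can also be derived from known results: one applies Bourgain's estimate~$\|\hat u\|_{L_1}\lesssim\|\nabla^du\|_{L_1}$ (see~\cite{PW}) on unit cubes and uses the boundedness of~$e^{i\Delta}$ on modulation spaces~\cite{BGOR}.

\paragraph{Comment on what is not proved.} Theorem~\ref{MultiplierTheorem} reaches each of the critical exponents~$\frac d2$ and~$\frac{d-\kappa}{2}$, but not both at once. We do not know whether~\eqref{MainInequality} holds with~$X=B^{d/2}_{\infty,1}$ and~$\tau=\frac{d-\kappa}{2}$. Further, the sufficient exponent~$\frac{d-\kappa}{2}$ and the necessary exponent~$\frac\nu2$ agree for the gradients, symmetric gradients, and closed forms considered above. For a general constraint they may differ, and in that case we do not determine the optimal value of~$\tau$.

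\end{document}
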